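\documentclass[12pt]{article}
\usepackage{hyperref,amsfonts,amssymb,amsmath}

\def\tr{\mathrm{tr}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\P{\mathbb{P}}
\def\A{\mathbb{A}}
\def\F{\mathbb{F}}
\def\V{\mathcal{V}}
\def\pp{\mathfrak{p}}

\begin{document}

\title{p-Curvature and geometric origin of second order operators with a free singular point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Bombieri--Dwork conjecture and Grothendieck's $p$-curvature conjecture for Fuchsian operators of order two having one singular point which is transcendental over the others. Both follow from a criterion: such an operator, if irreducible, is isomonodromic exactly when the determinants of its $p$-curvatures do not depend on that point.
\end{abstract}

\tableofcontents

\section{Introduction}

Let us begin with the operator
$$D_{t,b}=\frac{d}{dx}x(x-1)(x-t)\frac{d}{dx}+x-b.$$
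It has unipotent monodromy at $0,1,t,\infty$, and $b$ is its accessory parameter. For each prime $p$ it acts on $\F_p[t,b][x]/(x^p)$. The determinant $Det_p(t,b)$ of this action is its $p$-determinant. Kontsevich and Odesskii \cite{KO} found that $Det_p(t,0)$ agrees with $\lambda(t)^2$ modulo a high power of $t$, where $e^{\pm2\pi i\lambda}$ are the eigenvalues of the monodromy around the pair $0,t$. Thus the reductions modulo primes see one function of the monodromy near $t=0$. It is natural to ask whether they control the whole monodromy. Here is a sample answer.

{\bf Claim.} Let $b(t)$ be any algebraic function over $\overline{\Q}$. Then $Det_p(t,b(t))$ vanishes identically for only finitely many primes $p$.

The reason is that vanishing for infinitely many $p$ would force the entire monodromy representation to be independent of $t$, which is impossible for $D_{t,b}$. It becomes possible once apparent singularities are allowed. We will see that in this case the equation comes from geometry.

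We work with arbitrary Fuchsian operators of the form\footnote{The operator $\partial_x^2+q_1\partial_x+q_2$ is brought to this form by multiplying its solutions by $\exp\frac12\int q_1dx$. For a globally nilpotent operator this factor is an algebraic function.}
\begin{equation}\label{D}
D=\partial_x^2-Q,\qquad Q\in\C(x).
\end{equation}
So the poles of $Q$ are at most double and $Q=O(x^{-2})$ at infinity. Choose a finitely generated ring $\Lambda\subset\C$, smooth over $\Z$, and a monic polynomial $d(x)$ with $Q\in\Lambda[x,1/d]$. Put
$$A=\begin{pmatrix}0&1\\ Q&0\end{pmatrix},\qquad \psi_p=(\partial_x-A)^p \bmod p,\qquad \Delta_p=\det\psi_p .$$
The $p$-curvature $\psi_p$ is a traceless matrix over $(\Lambda/p)[x,1/d]$. The operator $D$ is \emph{globally nilpotent} if $\Delta_p=0$ for almost all $p$, that is, for all but finitely many. Enlarging $\Lambda$ affects only finitely many primes.

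Call a singular point \emph{essential} if its local monodromy is not $\pm1$. An essential singular point $t$ is \emph{free} if it is transcendental over the field generated by the other essential singular points. In this case $D$ can be regarded as a family depending algebraically on $t$. For every operator (\ref{D}) with a free singular point we prove the following.

\begin{itemize}
\item If $D$ is irreducible, then its monodromy is independent of $t$ if and only if $\partial_t\Delta_p=0$ for almost all $p$ (Theorem 1).
\item If $D$ is irreducible, then it is globally nilpotent if and only if its solutions form a direct summand in the first cohomology of a family of abelian varieties (Theorem 2). This is the Bombieri--Dwork conjecture, in its form for globally nilpotent operators \cite{Dw}.
\item If $\psi_p=0$ for almost all $p$, then all solutions of $D$ are algebraic (Theorem 3). This is Grothendieck's conjecture.
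\end{itemize}
Nothing is assumed about the other singular points. There may be any number of them, they may all be algebraic, and apparent singularities are allowed. In particular, every equation with four essential singular points and transcendental cross-ratio is covered. We also deduce a statement over number fields: up to scaling, only finitely many Ap\'ery-like recurrences of bounded height and arbitrary degree have an integral solution (Theorem 4).

Grothendieck's conjecture is known for Gauss--Manin connections \cite{K72}, in the solvable case \cite{CC,An,Bo}, and for local systems determined by their local monodromies \cite{EG}. The idea of studying it by degenerating the curve is due to Shankar \cite{Sh}. The closest earlier work is that of Patel, Shankar and Whang \cite{PSW}, who proved the conjecture in rank two on generic curves. On $\P^1$ this requires all singular points to be generic, whereas we need only one. They also derived isomonodromy from the vanishing of $\psi_p$, conditionally on a semisimplicity conjecture. These two papers do not treat nonzero $p$-curvature, which is the subject of Theorems 1 and 2. Lam and Litt \cite{LL} study a different condition, the vanishing of the $p$-curvature of the whole isomonodromy foliation. We do not prove either conjecture for operators without a free singular point, or in order greater than two.

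Section 2 shows that a Zariski dense monodromy representation is locally determined by its traces on loops which surround $t$ and one other point (Lemma 2). In Section 3 we use a version of the congruence of \cite{KO} to show that these traces are constant when $\Delta_p$ is (Lemma 5). Theorem 1 is proved in Section 4, and Theorems 2 and 3 in Section 5. Section 6 contains examples, the proof of the Claim, and Theorem 4.

\section{Lemmas on monodromy matrices}

Let $\pi$ be the fundamental group of the sphere with punctures $t,a_1,\dots,a_n$. A \emph{standard system} is a sequence of $n+1$ simple loops, one around each puncture, which meet only at the base point and have product $1$. Any $n$ of them generate $\pi$ freely. Replacing two neighbours $(u,v)$ by $(v,v^{-1}uv)$, or doing the inverse operation, gives another standard system. Fix one system $(g_0,\dots,g_n)$ in which $g_0$ surrounds $t$.

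Call a sequence $(g,h,h',\dots)$ \emph{admissible} if it is an initial segment of a standard system and $g$ surrounds $t$. The following operations preserve admissibility:
\begin{itemize}
\item deleting an entry other than the first;
\item replacing $(g,h,h')$ by $(g,h',h'^{-1}hh')$;
\item conjugating two neighbours by the same power of their product.
\end{itemize}
Let $\V\subset\pi$ be the set of products $gh$ with $(g,h)$ admissible. Each element of $\V$ is represented by a simple closed curve which separates $t$ and one of the $a_i$ from the remaining punctures.

{\bf Lemma 1.} Let $F=\C((s))$ and let $\rho:\pi\to SL_2(F)$ satisfy $\rho(g_0)\ne\pm1$. Suppose that the traces of $g_0,\dots,g_n$ and of all elements of $\V$ lie in $\C$. Then either all traces of $\rho$ lie in $\C[[s]]$, or $\rho(\pi)$ preserves a pair of points of $\P^1(F)$.

{\bf Proof.} We omit $\rho$ from the notation and let $\pi$ act on the Bruhat--Tits tree of $SL_2(F)$. Write $T_u$ for the subtree fixed by $u$. We use the following facts from \cite{Se}. If $\tr\, u\in\C[[s]]$, then $T_u\neq\emptyset$. If $T_u,T_v,T_{uv}$ are nonempty, then $T_u$ meets $T_v$. Finitely many subtrees which meet pairwise have a common vertex. In particular $T_g$ meets $T_h$ for every admissible pair $(g,h)$.

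The element $g$ has eigenvalues in $\C$ and is not $\pm1$. So either $\pm g$ is unipotent, or $g$ is semisimple and $T_g$ is the line joining its two fixed points in $\P^1(F)$.

We first prove the following statement.
\begin{quote}
$(*)$ If $(g,h,h')$ is admissible and $T_h\cap T_{h'}=\emptyset$, then $g$ is semisimple and each of $h,h'$ interchanges its two fixed points.
\end{quote}
The shortest path from $T_h$ to $T_{h'}$ lies in $T_g$, because $T_g$ meets both subtrees. Let $o$ be its first vertex and $\delta$ its first edge, and put $c=gh$. Then $g$ and $h$ fix $o$, while $g\delta=\delta$ and $h\delta\ne\delta$. Hence $c\delta\neq\delta$. For every $j\in\Z$ the pair $(c^jgc^{-j},h')$ is admissible. So the subtree $c^jT_g$, which contains $o$, meets $T_{h'}$ and therefore contains $\delta$. Thus $g$ fixes all the edges $c^{-j}\delta$.

The edges at $o$ form a copy of $\P^1(\C)$, on which $g,h$ act through their reductions $\bar g,\bar h\in SL_2(\C)$. The traces of $g,h,gh$ are constant, so they are equal to the traces of the reductions. There are two cases.

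If $\bar g\ne\pm1$, then $\bar g$ has at most two fixed points. They must be $\delta$ and $c\delta$, and $c$ interchanges them. Hence $g$ is semisimple and $\tr\,h=\tr\,gh=0$. In an eigenbasis of $g$ these two equations say that $h$ is antidiagonal.

If $\bar g=\pm1$, then $\pm g$ is unipotent and $\tr(\pm gh)=\tr\,h$. This equation says that $h$ fixes the unique fixed point of $g$ in $\P^1(F)$.

The same alternative holds for $h'$, as one sees from the triple $(g,h',h'^{-1}hh')$. In the unipotent case $h$ and $h'$ fix a common end of the tree, and each fixes a vertex. Then both fix a ray going to this end, contrary to $T_h\cap T_{h'}=\emptyset$. This proves $(*)$.

If the subtrees $T_{g_1},\dots,T_{g_n}$ meet pairwise, then $\pi$ fixes a vertex and all traces lie in $\C[[s]]$. Otherwise there is a standard system $(g,h,h',\dots)$ with $g=g_0$ and $T_h\cap T_{h'}=\emptyset$. By $(*)$, the elements $h,h'$ act on the line $T_g$ as reflections with distinct centres $o,o'$. So $u=hh'$ acts on it as a nontrivial translation.

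Let $f$ be any further member of this system. All triples $(g,u^jhu^{-j},f)$ are admissible. By $(*)$, either $f$ interchanges the ends of $T_g$, or $T_f$ meets $u^jT_h$ for every $j$. In the second case $T_f$, $T_g$ and $u^jT_h$ have a common vertex, which can only be $u^jo$. Then $f$ fixes the whole line $T_g$. So all generators preserve the pair of ends of $T_g$. $\square$

We now apply this to points at infinity of curves of representations, following the method of Culler and Shalen \cite{CSh}.

{\bf Lemma 2.} Let $\rho_0:\pi\to SL_2(\C)$ have Zariski dense image, with $\rho_0(g_0)\neq\pm1$. Every representation which is close enough to $\rho_0$ and has the same traces on $g_0,\dots,g_n$ and on $\V$ is conjugate to $\rho_0$.

{\bf Proof.} The conditions on traces define a closed subvariety of $\mathrm{Hom}(\pi,SL_2(\C))$. Since $\rho_0$ is irreducible, it suffices to show that the character is constant on each irreducible component through $\rho_0$.

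If not, there is an irreducible curve through $\rho_0$ in this subvariety on which some trace is not constant. Completing at a pole of this trace gives a representation into $SL_2(\C((s)))$ for which the first alternative of Lemma 1 fails. So it preserves a pair of points, and the squares of any two elements of its image commute. This identity then holds along the whole curve, and in particular for $\rho_0$. This contradicts Zariski density. $\square$

\section{p-Curvature depending on a parameter}

In Sections 3--5 the operator $D$ has a free singular point $t$, and $a_1,\dots,a_n$ are its other essential singular points. A M\"obius transformation with rational coefficients multiplies $\Delta_p$ by a $2p$-th power of its derivative. So we may assume that $\infty$ is not singular.

Fix an algebraically closed field $k\subset\C$ which contains the $a_i$ but not $t$, such that the coefficients of $Q$ lie in a finite extension $K\subset\C$ of $k(t)$.\footnote{Complete a transcendence basis of $\Q(a_1,\dots,a_n)$, together with $t$, to one of the field generated by all the data. Then remove $t$ and take the algebraic closure. Any choice of $k$ is allowed in what follows.} We replace $K$ by a finite extension whenever convenient. The derivation $\partial_t$ of $k(t)$ extends to $K$, and we take $\Lambda\subset K$ stable under it.

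Let $S$ be a smooth affine curve over $k$ with function field $K$. Then $D$ is the member $D_{z_*}$ of a family $D_z$, $z\in S(\C)$, where $z_*$ is given by the inclusion $K\subset\C$. Shrink $S$ so that the singular points stay distinct and $t$ makes $S$ a finite unramified cover of an open subset of $\A^1\setminus\{a_1,\dots,a_n\}$. Inessential singular points remain inessential. Indeed, this means that the difference of exponents is a given integer and that no logarithms occur, and these algebraic conditions hold at the generic point. So for $z$ near $z_*$ the projective monodromy of $D_z$ is a representation of $\pi$. We lift it to
$$\rho_z:\pi\to SL_2(\C),$$
holomorphically in $z$. Throughout this Section we assume:
\begin{equation}\label{H}
\partial_t\Delta_p=0\text{ for almost all }p,\quad\text{or}\quad\Delta_p=0\text{ for infinitely many }p.
\end{equation}

We will use two known facts. First, let $w$ solve the Riccati equation $\partial_xw+w^2=Q$. Then $\partial_x-A$ acts on the line spanned by $(1,w)^T$ as $\partial_x-w$, and Jacobson's formula gives
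\begin{equation}\label{chi}
\Delta_p=-\chi_p^2,\qquad \chi_p=w^p+\partial_x^{p-1}w .
\end{equation}
Second, we need the solvable case of Grothendieck's conjecture \cite{CC,An,Bo}. It states that if a connection on a curve in characteristic zero has a virtually solvable differential Galois group and zero $p$-curvature for almost all $p$, then its solutions are algebraic.\footnote{The passage from number fields to finitely generated fields is in \cite{An}.} Applied to the equation for $\int f\,dx$, it says that for an algebraic function $f$
\begin{equation}\label{exact}
\partial_x^{p-1}f\equiv0 \bmod p\ \text{ for almost all }p\quad\Longrightarrow\quad f\,dx\text{ is exact}.
\end{equation}

Let $z_0$ be any point of the compactification of $S$ and let $s$ be a local parameter at $z_0$. We embed $\overline K$ into the field of Puiseux series in $s$ over $k$. For $a\in\overline K$ and $m\in\Q$ write
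$$Q_{a,m}(y):=s^{2m}Q(a+s^my)=s^{\nu(a,m)}\big(q(y)+\text{positive powers of }s\big),\qquad 0\neq q\in k(y).$$
For given $a$ and $m$ we can enlarge $K$ and replace $s$ by a root, so that only integer powers of $s$ occur. By Eisenstein's theorem, the substitution $x=a+s^my$ then maps $\Lambda[x,1/d]$ into $\mathcal O((s))$. Here $\mathcal O$ is obtained from $R[y]$ by inverting a monic polynomial, and $R\subset k$ is finitely generated.

The determinant of the $p$-curvature of $\partial_y^2-Q_{a,m}$ is $s^{2mp}\Delta_p$. We have $\partial_x\Delta_p=0$, since $\psi_p$ commutes with $\partial_x-A$. So the derivative of this determinant in $s$, with $y$ fixed, is $s^{2mp}t'(s)\,\partial_t\Delta_p$. Therefore (\ref{H}) holds for $\partial_y^2-Q_{a,m}$, with $\partial_s$ in place of $\partial_t$.

The next lemma says that $D$ has good reduction on every disc. For vanishing $p$-curvature, compare \cite{Sh,PSW}.

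{\bf Lemma 3.} We have $\nu(a,m)\geq0$ for all $z_0,a,m$. The exponents of $D_z$ do not depend on $z$.

{\bf Proof.} Factoring $Q$ into linear factors shows that $\nu(a,m)$ is a piecewise linear function of $m$ with finitely many rational breaks. Its right derivative is $2+\mathrm{ord}_{y=0}\,q$, and its left derivative is $2+\deg q$.

The function $\nu$ attains a minimum. Indeed, it depends only on the disc $\{\mathrm{ord}(x-a)\ge m\}$. As long as this disc contains no pole of $Q$, enlarging it decreases $\nu$. So we may take $a$ among the finitely many poles. For such $a$ the Fuchs condition shows that the slope is nonnegative for $m\gg0$ and nonpositive for $m\ll0$.

Take $(a,m)$ at which the minimum is attained. The same is then true of $(a+cs^m,m)$ for every $c\in k$. Hence $\deg q\leq-2$ and all poles of $q$ are at most double. This means that the differential $\sqrt q\,dy$ has at most simple poles on the complete curve with function field $k(y,\sqrt q)$. In particular it is not exact.

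Suppose that $\nu(a,m)=-2r<0$. We may assume that $r$ is an integer. The equation $\partial_yw+w^2=Q_{a,m}$ has a solution
$$w=s^{-r}\sqrt q+\sum_{j>-r}w_js^j.$$
The recursion for the $w_j$ divides only by $2\sqrt q$. So all $w_j$ lie in one finitely generated ring, in which $\sqrt q$ is a unit, and $w$ can be reduced modulo almost all $p$. The series $\chi_p$ in (\ref{chi}) begins with $s^{-pr}\sqrt q^{\,p}$, so it is invertible. This excludes the second alternative in (\ref{H}). The first one gives
$$0=\partial_s\chi_p=\partial_y^{p-1}\partial_sw=-rs^{-r-1}\,\partial_y^{p-1}\sqrt q+\dots$$
for almost all $p$. By (\ref{exact}) the differential $\sqrt q\,dy$ is exact, a contradiction.

Finally, let $a$ be a double pole of $Q$ and let $\alpha\in K$ be the coefficient of $(x-a)^{-2}$. Then $\nu(a,m)=\mathrm{ord}\,\alpha$ for $m\gg0$. So $\alpha$ has no pole at any $z_0$ and lies in $k$. $\square$

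Put $\theta=y\partial_y$. The $p$-curvature of a system $\theta-M$ in the direction $\theta$ is $(\theta-M)^p-(\theta-M)$.

{\bf Lemma 4.} Let $M=M_0+sM_1(y)+s^2M_2(y)+\dots$ be a traceless $2\times2$ matrix, where $M_0$ is constant and the entries of $M_j$ lie in $k[y,y^{-1}]$. Suppose that the series converges near $|y|=1$, $s=0$. Then there is $h\in k[[s]]$ with the following properties.

{\bf 1.} The trace of the monodromy of $\theta-M$ along $|y|=1$ has Taylor series $\pm2\cos(2\pi\sqrt h)$.

{\bf 2.} For each $N$ and almost all $p$, the determinant of the $p$-curvature is
\begin{equation}\label{cong}
-h\,\big(1-h^{(p-1)/2}\big)^2\quad\text{modulo }p\text{ and }s^N.
\end{equation}

When $h(0)=0$ and $p$ is large, the expression (\ref{cong}) reduces to $-h$. This is the formula of \cite{KO}, where it is proved with $N$ proportional to $p$. We need arbitrary $h(0)$, but no control of $N$.

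{\bf Proof.} Suppose first that the eigenvalues of $M_0$ are $\pm l/2$ for a nonzero integer $l$. Diagonalize $M_0$, make the gauge transformation $\mathrm{diag}(y^l,1)$, and add the scalar $l/2$. This makes $M_0=0$. It changes the monodromy by conjugation and a sign, and the $p$-curvature by conjugation. So we may assume that $l-\mathrm{ad}\,M_0$ is invertible for all nonzero integers $l$.

A gauge transformation $1+s^jG_j(y)$ changes $M_j$ by $[M_0,G_j]-\theta G_j$ and does not change the lower terms. We can thus remove the nonconstant part of $M_j$ using a Laurent polynomial $G_j$. By induction we obtain $G=1+O(s)$, whose coefficients are Laurent polynomials in $y$, such that
$$G^{-1}(\theta-M)G=\theta-C,\qquad C\in \mathrm{Mat}_2(k[[s]]).$$
The series $\tr\,C=-\theta\log\det G$ is independent of $y$ and has no term $y^0$, so it is zero. Put $h=-\det C$, so that $C^2=h$.

The truncation of $G$ modulo $s^N$ is a polynomial in $s,y,y^{-1}$. Using it as an analytic gauge transformation, we see that the monodromy is conjugate to $\exp(2\pi iC)$ up to $O(s^N)$. This proves 1. The same truncation can be reduced modulo almost all $p$. Hence modulo $p$ and $s^N$ the $p$-curvature is conjugate to $C-C^p=(1-h^{(p-1)/2})\,C$. This proves 2. $\square$

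We next replace the loops in $\V$ by small circles. Represent $\gamma\in\V$ by a curve bounding a disc which contains $t$, one point $a_i$, and no other $a_j$. Move $t$ towards $a_i$ inside this disc, along a path which lifts to $S$. The lifted path tends to a point $z_0$ of the compactification. Let $s$ be a local parameter there. For $0<m<\mathrm{ord}(t-a_i)$ and small $s$, the curve $\gamma$ is isotopic, in the complement of the essential singular points, to the circle
\begin{equation}\label{circle}
x=a_i+s^my,\qquad |y|=1 .
\end{equation}

Let $f$ be a nonzero rational function on $\P^1\times S$. Take a rational $m$ which is not the order of $x-a_i$ at any zero or pole of $f$. After replacing $s$ by a root, factorization of $f$ gives
\begin{equation}\label{expand}
f(a_i+s^my)=c\,s^{\nu}y^l\big(1+sf_1(y)+s^2f_2(y)+\dots\big),\qquad c\ne0 .
\end{equation}
The $f_j$ are Laurent polynomials and the series converges near $|y|=1$, $s=0$. The integer $l$ is the slope of the piecewise linear function $\nu(m)$. So after excluding finitely many more values of $m$ we have either $\nu\neq0$ or $l=0$.

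{\bf Lemma 5.} For every $\gamma\in\V$ the trace of $\rho_z(\gamma)$ does not depend on $z$.

{\bf Proof.} The square of this trace continues analytically along the path above. So it is enough to treat the circle (\ref{circle}) for small $s$.

Apply (\ref{expand}) to $f=(x-a_i)^2Q$. By Lemma 3 we have $\nu\geq0$. Therefore
$$M=\begin{pmatrix}-1/2&1\\ y^2Q_{a_i,m}&1/2\end{pmatrix}$$
satisfies the assumptions of Lemma 4. If $Du=0$, then $y^{-1/2}(u,\theta u)^T$ is annihilated by $\theta-M$. So this system has the same monodromy as $D$ up to sign, and the determinant of its $p$-curvature is $y^{2p}s^{2mp}\Delta_p$.

By (\ref{H}), the derivative of this determinant in $s$ vanishes for infinitely many $p$. Differentiating (\ref{cong}), we obtain for each $N$ and infinitely many $p$
$$h'(s)\,\big(1-h^{(p-1)/2}\big)\equiv0\quad\text{modulo }p\text{ and }s^{N-1}.$$
Suppose that $h=h_0+h_js^j+\dots$ with $j\geq1$ and $h_j\neq0$. Take $N=2j+1$. In the ring of coefficients invert $2jh_j$, and also $h_0$ if it is nonzero. This excludes finitely many primes. We get
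$$1-h^{(p-1)/2}\equiv0\quad\text{modulo }p\text{ and }s^{j+1}.$$
If $h_0=0$, the left side has constant term $1$. If $h_0\neq0$, its coefficient at $s^j$ is the unit $\frac12h_0^{(p-3)/2}h_j$. Both cases are impossible. So $h$ is constant, and by Lemma 4 so is the trace. $\square$

\section{Relation to isomonodromic deformations}

We call $D$ \emph{isomonodromic} if there is a traceless matrix $B$ over $K(x)$ such that
\begin{equation}\label{flat}
\partial_tA-\partial_xB+[A,B]=0 .
\end{equation}
This says that $\partial_x-A$ and $\partial_t-B$ commute, so the monodromy of $D_z$ is locally constant up to conjugation.

For irreducible $D$ the converse is classical. If the monodromy is constant, choose a fundamental matrix $Y(x,z)$ of determinant $1$, holomorphic in $z$, whose monodromy matrices do not depend on $z$. At $z=z_*$ the matrix $B=\partial_tY\cdot Y^{-1}$ is single-valued and has moderate growth. So it is a solution of (\ref{flat}) over $\C(x)$, with poles only at the poles of $A$. Since (\ref{flat}) is a linear system with coefficients in $K$, it has a solution over $K(x)$.

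{\bf Theorem 1.} Let $D$ be an irreducible operator (\ref{D}) with a free singular point $t$. Then $D$ is isomonodromic if and only if $\partial_t\Delta_p=0$ for almost all $p$. It is also isomonodromic if its monodromy is Zariski dense in $SL_2$ and $\Delta_p=0$ for infinitely many $p$.

{\bf Proof.} If (\ref{flat}) holds, then $\psi_p$ commutes with $\partial_t-B$ for almost all $p$. So $\partial_t\psi_p=[B,\psi_p]$ and $\partial_t\Delta_p=0$.

Conversely, suppose that the monodromy is Zariski dense and that (\ref{H}) holds. By Lemmas 3 and 5, the traces of $\rho_z$ on $g_0,\dots,g_n$ and on $\V$ are constant. Since $t$ is essential, $\rho_{z_*}(g_0)\neq\pm1$. By Lemma 2 all $\rho_z$ with $z$ near $z_*$ are conjugate. The monodromy of $D_z$ differs from $\rho_z$ by a character with values $\pm1$, which is constant by continuity. Hence $D$ is isomonodromic.

It remains to treat the case where the monodromy is irreducible but not dense, and $\partial_t\Delta_p=0$ for almost all $p$. A subgroup of finite index in the monodromy group is then diagonalizable. So the Riccati equation has two distinct algebraic solutions $w_1,w_2$. By specialization we may take them in a finite Galois extension $L$ of $K(x)$.

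Formula (\ref{chi}) for $w_i$ gives $\chi_p\,\partial_t\chi_p=0$. For almost all $p$ we may work in a smooth $\F_p$-algebra, which is a product of domains. On each factor $\chi_p=0$ or $\partial_t\chi_p=0$. In either case
$$0=\partial_t\chi_p=\partial_x^{p-1}\partial_tw_i .$$
By (\ref{exact}), after enlarging $L$ we have $\partial_tw_i=\partial_xv_i$ with $v_i\in L$. In the frame $(1,w_1)^T,(1,w_2)^T$ the operator $\partial_x-A$ becomes $\partial_x-\mathrm{diag}(w_1,w_2)$, which commutes with $\partial_t-\mathrm{diag}(v_1,v_2)$. So (\ref{flat}) has a solution over $L$. Average it over the Galois group and take the traceless part. $\square$

\section{Relation to abelian varieties}

We say that $D$ \emph{comes from abelian varieties} if, on some nonempty Zariski open $W\subset\P^1$, its local system of solutions is a direct summand of $R^1f_*\C$ for an abelian scheme $f:X\to W$.

By Weil restriction, it is enough to check this after pulling back to a finite cover of $W$. It is also enough to check it up to a twist of rank one. Indeed, the determinant of a summand of $R^1f_*\C$ has finite order \cite[4.2.8]{De}, so the twist becomes trivial on a finite cover.

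We use the theorem of Corlette and Simpson \cite{CS}, in the form given by Loray, Pereira and Touzet \cite[Corollary B]{LPT}. Let $U$ be a smooth complex quasiprojective variety and let $\varrho:\pi_1(U)\to SL_2(\C)$ be Zariski dense. Then the projectivization of $\varrho$ is a pullback, either of a representation of an orbifold curve, or of a tautological representation of a polydisk Shimura orbifold. On a finite cover, the tautological representations are projectivizations of summands in the first cohomology of the universal abelian scheme \cite[Section 9]{CS}.

{\bf Lemma 6.} Let $D$ have a free singular point, rational exponents and Zariski dense monodromy. If $D$ is isomonodromic, then it comes from abelian varieties.

{\bf Proof.} The operators $\partial_x-A$ and $\partial_t-B$ define a flat connection on a Zariski open subset $U\subset\P^1\times S$. Its monodromy $\varrho$ is Zariski dense, and its restriction to the fibre over $z_*$ is the monodromy of $D$. In the Shimura case we are done by restricting to this fibre.

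In the other case we have a map $\phi$ from $U$ to an orbifold curve. It is not constant on the fibre over $z_*$, because the monodromy there is infinite. So the compactified curve is $\P^1$. Thus $\varrho$ is projectively the pullback of a local system $\eta$ on $\P^1\setminus E$, where $E$ is the set of points with nontrivial projective local monodromy. By density $|E|\geq3$. We will show that $|E|=3$.\footnote{When all singular points move independently, the corresponding pullbacks were classified by Diarra \cite{Di}.}

Suppose that $|E|\geq4$. Lift $\eta$ to $SL_2(\C)$. The conjugacy classes of its local monodromies have dimension $2$. So the tuples in these classes with product $1$ form a variety of dimension at least $2|E|-3>3$ at $\eta$. Hence there is an analytic arc $\eta_\epsilon$ with $\eta_0=\eta$, on which the local conjugacy classes are constant and the character is not.

Consider the projective local systems $\phi^*\eta_\epsilon$. The map $\phi$ sends a small loop around a divisor of $\P^1\times S$ to a power of a small loop around a point of $\P^1$. So the conjugacy class of the monodromy along this loop does not depend on $\epsilon$. For $\epsilon=0$ it is trivial for all horizontal divisors other than $x=t$ and $x=a_i$. After removing from $S$ finitely many points different from $z_*$, all $\phi^*\eta_\epsilon$ therefore extend to the complement of the divisors $x=t$ and $x=a_i$. Restricting to the fibre over $z_*$ and lifting, we get a continuous family $\rho^\epsilon:\pi\to SL_2(\C)$ with $\rho^0=\rho_{z_*}$. Its traces on $g_0,\dots,g_n$ are constant.

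Its traces on $\V$ are also constant. Indeed, each $\gamma\in\V$ is freely homotopic in this complement to a circle (\ref{circle}), and for general $m$ and small $s$ this circle lies in $U$ and avoids $\phi^{-1}(E)$. Apply (\ref{expand}) to $\phi$. Since $\nu\neq0$ or $l=0$, the image of the circle lies in a small disc around one point of $\P^1$. So the monodromy along $\gamma$ is conjugate to a fixed power of a local monodromy of $\eta_\epsilon$.

By Lemma 2, all $\rho^\epsilon$ with small $\epsilon$ are conjugate. Thus the $\eta_\epsilon$ are projectively conjugate on a subgroup of finite index in $\pi_1(\P^1\setminus E)$, which we may take to be normal. Its image is Zariski dense and has trivial centralizer in $PSL_2$. Hence the $\eta_\epsilon$ are projectively conjugate on the whole group, a contradiction.

So $|E|=3$. The map $\phi$ sends the completed fibre over $z_*$ onto $\P^1$. Hence a nonzero power of each local monodromy of $\eta$ is projectively a local monodromy of $D$, and its eigenvalues are roots of unity. By Riemann's theorem, $\eta$ is projectively the monodromy of an irreducible hypergeometric equation with rational parameters. Euler's integral realizes this equation as a summand in the first cohomology of a family of cyclic covers of $\P^1$. Pulling back their Jacobians by $\phi$ finishes the proof. $\square$

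{\bf Theorem 2.} Let $D$ be an irreducible operator (\ref{D}) with a free singular point. Then $D$ is globally nilpotent if and only if it comes from abelian varieties.

If the monodromy is Zariski dense and the exponents are rational, these conditions are also equivalent to each of the following: $\Delta_p=0$ for infinitely many $p$; $D$ is isomonodromic.

{\bf Proof.} Katz proved in \cite{K70} that Gauss--Manin connections are globally nilpotent, and that globally nilpotent operators have rational exponents. In the Zariski dense case all the assertions now follow from Theorem 1 and Lemma 6.

Suppose that $D$ is globally nilpotent and its monodromy is not dense. In the frame defined by $w_1,w_2$ in the proof of Theorem 1, the $p$-curvature is diagonal. Being nilpotent, it is zero. By the solvable case of Grothendieck's conjecture, the local system becomes trivial on a finite cover. So $D$ comes from abelian varieties. $\square$

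{\bf Theorem 3.} Let $D$ be an operator (\ref{D}) with a free singular point. If $\psi_p=0$ for almost all $p$, then all solutions of $D$ are algebraic.

{\bf Proof.} Proper algebraic subgroups of $SL_2$ are virtually solvable, so we may assume that the monodromy is Zariski dense. By Theorem 2, the solutions form a summand of $H=R^1f_*\C$ for an abelian scheme $f:X\to W$. The rest is Katz's argument from \cite{K72}, which we recall.

The algebra of monodromy endomorphisms of $R^1f_*\Q$ is semisimple and carries a Hodge structure \cite[Section 4]{De}. Its centre is a product of fields, so it has type $(0,0)$ and acts on $X$ up to isogeny. Replace $X$ by the isogeny factor corresponding to one of these fields $L$. Then $H=\bigoplus H_\tau$, the sum being over the embeddings $\tau:L\to\C$. We may choose $L$ so that some $H_{\tau_0}$ is a direct sum of copies of the local system of $D$. Both connections are regular, so $H_{\tau_0}$ has zero $p$-curvature for almost all $p$.

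Spread everything out over a finitely generated ring containing the integers of the Galois closure of $L$. Take a closed point over a prime of this Galois closure with Frobenius element $\sigma$. Katz's formula \cite[Theorem 3.2]{K72} identifies the $p$-curvature of $H$, up to sign, with the Frobenius pullback of the Kodaira--Spencer map, compatibly with endomorphisms. Therefore the Kodaira--Spencer map of $H_{\sigma^{-1}\tau_0}$ vanishes at this point.

By Chebotarev's theorem each $\sigma$ occurs on a Zariski dense set of closed points. So the Kodaira--Spencer map of $H$ is zero in characteristic zero. The monodromy of $H$ then preserves a lattice and a definite Hermitian form, and is finite. Since $D$ is Fuchsian, its solutions are algebraic. $\square$

\section{Examples}

{\bf Example 1.} We return to $D_{t,b}$ and prove the Claim. Put $P=x(x-1)(x-t)$. Multiplying the solutions by $\sqrt P$ gives an operator (\ref{D}) with
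$$Q=\frac{P''}{2P}-\frac{P'^2}{4P^2}-\frac{x-b}{P}.$$
At each of $0,1,t,\infty$ the leading coefficient of $Q$ is $-1/4$. So the exponents coincide and the local monodromy is, up to sign, a nontrivial unipotent matrix. A solution with rational logarithmic derivative would be $\sqrt P$ times a polynomial, while the exponents at infinity force growth $x^{1/2}$. Hence the monodromy is irreducible. As it contains a nontrivial unipotent element, it is Zariski dense.

Let $b$ be an algebraic function of $t$, so that $t$ is free. Suppose that $Det_p(t,b)=0$. Then $D_{t,b}$ has a nonzero polynomial solution modulo $p$, since it commutes with $x^p$ and preserves the polynomials of degree less than $p$. Multiplying this solution by $P^{(p+1)/2}$ gives a solution of $\partial_x^2-Q$. Hence $\Delta_p=0$. If this happens for infinitely many $p$, then the operator is isomonodromic by Theorem 1.

We show that it is not. For the entry $\xi=B_{12}$, equation (\ref{flat}) gives
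\begin{equation}\label{xi}
\partial_tQ=2Q\xi'+Q'\xi-\tfrac12\xi''' .
\end{equation}
A pole of $\xi$ at an ordinary point would give a pole of the right side, so there are none. If $\xi\sim c(x-a)^j$ at a singular point $a$, then the coefficient of the right side at $(x-a)^{j-3}$ is $-\frac c2(j-1)^3$. The same holds at infinity with $x$ in place of $x-a$. The left side has a triple pole at $t$, at most simple poles at $0$ and $1$, and is $O(x^{-3})$ at infinity. So $\xi$ is a polynomial of degree at most one which vanishes at $0$ and $1$. Thus $\xi=0$, which contradicts (\ref{xi}). The Claim follows.

{\bf Example 2.} Pull back the equation for ${}_2F_1(\frac14,\frac14;1;\zeta)$ by
$$\zeta=-\frac{(x-1)(x-t)}{(1-\sqrt t)^2\,x}=1-\frac{(x-\sqrt t)^2}{(1-\sqrt t)^2\,x}.$$
The result again has four essential singular points $0,1,t,\infty$ with unipotent projective monodromy. It also has an apparent singularity at $x=-\sqrt t$. It is globally nilpotent and isomonodromic, with Zariski dense monodromy.

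In general, take an irreducible globally nilpotent operator with four essential singular points and transcendental cross-ratio. By Theorem 1 its monodromy is fixed by a subgroup of finite index in the pure mapping class group. The finite orbits of this group, which correspond to algebraic solutions of the sixth Painlev\'e equation, were classified by Lisovyy and Tykhyy \cite{LT}. So the monodromy of every such operator appears in their classification.

{\bf Example 3.} Consider the Ap\'ery-like recurrence
$$(n+1)^2u_{n+1}=\big(\alpha n(n+1)+\mu\big)u_n-\beta n^2u_{n-1},\qquad u_{-1}=0,\quad u_0=1 .$$
The scaling $(\alpha,\beta,\mu)\mapsto(c\alpha,c^2\beta,c\mu)$ multiplies $u_n$ by $c^n$. Call a triple of algebraic integers with $\beta(\alpha^2-4\beta)\neq0$ \emph{integral} if all $u_n$ are algebraic integers. Zagier \cite{Za} searched for such triples over $\Z$ and conjectured that his list is complete; see also \cite{Be}. The next theorem does not settle this conjecture. Its point is that the degree of the triple is not bounded.

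{\bf Theorem 4.} For every $H$, the integral triples of Weil height at most $H$ fall into finitely many classes under scaling.

The proof uses the $p$-adic determinant method, as in \cite{HB}. For a related finiteness statement in one variable see \cite{BZ}.

{\bf Lemma 7.} Let $Z$ be a set of points of bounded height in $\A^m$ whose coordinates are algebraic integers. Fix a number field $k_0$ and a constant $C$. Suppose that for almost all $p$ there are a prime $\pp\,|\,p$ of $k_0$ and a $\pp$-integral polynomial $F_p$ of degree at most $Cp$, nonzero modulo $\pp$, whose values on $Z$ are divisible by $\pp$. Then $Z$ is not Zariski dense.

{\bf Proof.} Suppose that it is dense. Let $r$ be a large even integer and put $N=\binom{r+m}{m}$. Choose $N$ points of $Z$ such that the determinant $\delta$ of the values of the monomials of degree at most $r$ is nonzero. It is an algebraic integer. Let $\ell$ be the average of $\log|\delta'|$ over its conjugates $\delta'$. The bound on heights gives $\ell\leq\log N!+O(Nr)=O(Nr)$.

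Put $j_p=\lfloor r/(2Cp)\rfloor$. The products of $F_p^{j_p}$ with the monomials of degree at most $r/2$ have degree at most $r$ and are linearly independent modulo $\pp$. So they form part of a basis of the $\pp$-integral polynomials of degree at most $r$. There are at least $2^{-m}N$ of them, and their values on $Z$ are divisible by $\pp^{j_p}$. Hence
$$\ell\geq\frac{2^{-m}N}{[k_0:\Q]}\sum_pj_p\log p,$$
the sum being over almost all $p$. By Mertens' theorem this sum is asymptotic to $\frac{r}{2C}\log r$. For large $r$ the two bounds contradict each other. $\square$

{\bf Proof of Theorem 4.} The polynomial $U_p=p!^2u_p\in\Z[\alpha,\beta,\mu]$ has degree $p$, is monic in $\mu$, and is homogeneous for the scaling. Its value at an integral triple is divisible by $p$. A triple with $\beta(\alpha^2-4\beta)\ne0$ can be scaled to the form $(1+t,t,b)$ with $t\neq0,1$. We have
$$D_{t,b}\,x^n=(n+1)^2x^{n+1}-\big((1+t)n(n+1)+b\big)x^n+tn^2x^{n-1}.$$
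Expanding the tridiagonal determinant gives $U_p(1+t,t,b)\equiv(-1)^pDet_p(t,b)$ modulo $p$.

The set of integral triples of height at most $H$ is stable under scaling by roots of unity. So each irreducible component $Y$ of its Zariski closure is stable under all scalings. We must show that $m=\dim Y$ equals $1$. Suppose that $m\geq2$, and let $Y$ be defined over a number field $k_0$.

For almost all $p$ the polynomial $U_p$ does not vanish identically on $Y$ modulo $p$. If $Y=\A^3$, or if $t$ is constant on $Y$, this holds because $U_p$ is monic in $\mu$. Otherwise $b$ is an algebraic function of $t$ on $Y$, and it holds by the Claim. So for almost all $p$ there is a prime $\pp\,|\,p$ of $k_0$ such that $U_p$ is nonzero on the reduction of $Y$ modulo $\pp$. This reduction is irreducible and reduced for almost all $\pp$.

Since $Y$ is $\A^3$ or a hypersurface, there is a linear projection $Y\to\A^m$ with integer coefficients which is finite and flat outside finitely many primes. Let $F_p$ be the norm of $U_p$ for this projection. It has degree $O(p)$, is nonzero modulo $\pp$, and is a multiple of $U_p$ in the coordinate ring of $Y$. So Lemma 7 applies to the projections of the integral triples of height at most $H$ lying on $Y$. But these projections are Zariski dense in $\A^m$, a contradiction. $\square$

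\end{document}
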